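\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Maximal entropy for Sinai billiard flows by counting words]{The measure of maximal entropy of a finite horizon Sinai billiard flow, by counting words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Baladi, Carrand, and Demers that provides the unique measure of maximal entropy (MME) of a finite horizon Sinai billiard flow $\Phi^t$: under a sparse recurrence condition, for $0\le t\le\htop(\Phi^1)$, the potential $-t\tau$ has a unique equilibrium measure, which is Bernoulli, fully supported, and adapted. The proof counts words in the natural coding of the billiard map. It uses no transfer operator, no small singular pressure condition, and no bootstrap in $t$. Sparse recurrence is needed only for adaptedness, so the MME of the flow is unique for every finite horizon table.
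\end{abstract}

\maketitle

\section{Introduction and Main Result}

\subsection{Background}
An invariant probability measure of a continuous flow $\Phi^t$ on a compact space is a measure of maximal entropy (MME) if its Kolmogorov entropy under $\Phi^1$ equals the topological entropy $\htop(\Phi^1)$. For uniformly hyperbolic systems, a classical route to the MME, due to Bowen \cite{Bo}, is to count orbit segments and glue them together. Climenhaga and Thompson \cite{CT} showed that it is enough to glue the segments in a good class, provided that every segment becomes good after removing two ends of small entropy.

Sinai billiards are uniformly hyperbolic, but singular. The table $Q$ is the complement in $\mathbb T^2$ of finitely many disjoint closed convex scatterers, whose boundaries are $C^3$ with positive curvature $\cK$. The billiard flow $\Phi^t$ is the suspension, under the flight time $\tau$, of the collision map $T$ on $M=\partial Q\times[-\frac\pi2,\frac\pi2]$. Tangential collisions make $T$ and $\tau$ discontinuous. By Abramov's formula, the MMEs of the flow correspond to the equilibrium measures of $T$ for $-\htop(\Phi^1)\tau$.

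Baladi and Demers \cite{BD1} constructed the MME of the map, under a sparse recurrence condition, using a transfer operator on anisotropic spaces. Carrand \cite{Ca1} extended this construction to piecewise H\"older potentials satisfying a condition of small singular pressure. That condition requires a lower bound on the weighted growth of every long stable curve. Hyperbolicity gives such a bound when the potential oscillates little. Baladi, Carrand, and Demers \cite{BCD} reached $-\htop(\Phi^1)\tau$ by a bootstrap along the family $-t\tau$, adapted from \cite{BD2}.

Parts of the result have since been obtained in other ways. Carrand \cite{Ca2} proved the existence of equilibrium measures directly, and Lima, Obata, and Poletti \cite{LOP} proved that at most one of them is adapted. The closest work to ours is that of Climenhaga and Day \cite{CD}. They code $T$ by a subshift and show that the MME of the \emph{map} is unique and mixing for every finite horizon table. They do not treat the flow, the Bernoulli property, or adaptedness.

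Our purpose is to prove the whole main theorem of \cite{BCD} by an elementary count of words. We use neither the lemmas of \cite{BCD} nor the theorems of \cite{Ca1}. The only facts about billiards that we quote are (B1)--(B5) in \S\ref{facts}, which concern the geometry of $T$ and its smooth invariant measure.

\subsection{Results}
We always assume finite horizon: every trajectory has a non-tangential collision. Then $\tau$ is bounded, and $\tau_{\min}=\inf\tau>0$. In the usual coordinates $(r,\vf)$ on $M$, put
\[
\cS_0=\{|\vf|=\pi/2\}\,,\qquad \cS_{\pm n}=\bigcup_{i=0}^nT^{\mp i}\cS_0\,.
\]
Let $\MM_{-k}^n$ be the set of connected components, called \emph{cells}, of $M\setminus(\cS_{-k}\cup\cS_n)$. A \emph{potential} is a bounded Borel function $g$ on $M$ that is H\"older on each element of $\MM_0^1$. With $\Sigma_ng=\sum_{i<n}g\circ T^i$, set
\[
P_*(g)=\lim_{n\to\infty}\frac1n\log\sum_{A\in\MM_0^n}\sup_Ae^{\Sigma_ng}\,,\qquad
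P(g)=\sup_\nu\Bigl\{h_\nu(T)+\int g\,d\nu\Bigr\}\,,
\]
where $\nu$ ranges over the ergodic $T$-invariant probability measures. An invariant probability measure realising $P(g)$ is an \emph{equilibrium measure}. It is \emph{$T$-adapted} if $\log d(\cdot,\cS_{\pm1})$ is integrable. We abbreviate $P_*(-t\tau)$ and $P(-t\tau)$ to $P_*(t)$ and $P(t)$.

Finally, fix $\vf_0<\pi/2$ and $n_0\ge1$. Let $s_0\in(0,1]$ be such that at most $s_0n_0$ of any $n_0$ consecutive collisions have $|\vf|>\vf_0$. The following is \cite[Theorem~1.4]{BCD}.

\begin{theorem}\label{main}
Let $T$ be a finite horizon Sinai billiard map, and assume that
\begin{equation}\label{sparse}
P_*(t)+t\tau_{\min}>s_0\log2\quad\text{at }t=\htop(\Phi^1)\,.
\end{equation}
Then, for every $t\in[0,\htop(\Phi^1)]$, we have $P_*(t)=P(t)$, and $-t\tau$ has a unique equilibrium measure. This measure is Bernoulli, positive on nonempty open sets, and $T$-adapted.
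\end{theorem}

Since our argument treats one potential at a time, it proves more.

\begin{theorem}\label{general}
Let $g$ be a potential with $\Delta:=P_*(g)-\sup g>0$. Then $P_*(g)=P(g)$, and $g$ has a unique equilibrium measure $\mu$. This measure is Bernoulli and positive on nonempty open sets. If $0<\gamma<\Delta/(s_0\log2)$, there is $C$ such that
\begin{equation}\label{nbhd}
\mu\{x: d(x,\cS_{\pm1})<\ve\}\le C|\log\ve|^{-\gamma}\,,\qquad\forall\,\ve\in(0,1/2)\,.
\end{equation}
In particular, $\mu$ is $T$-adapted if $\Delta>s_0\log2$.
\end{theorem}

\begin{cor}\label{flow}
Every finite horizon Sinai billiard flow has a unique MME, and this measure has full support.
\end{cor}

To our knowledge, the uniqueness in Corollary~\ref{flow} is new without \eqref{sparse}.\footnote{Under \eqref{sparse}, \cite[Corollary~1.5]{BCD} adds that the MME is Bernoulli and adapted for the \emph{flow}. That passage from the map to the flow is taken there from \cite[\S7]{Ca1}. It is not part of Theorem~\ref{main}, and we do not reprove it.}

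The paper is organised as follows. Section~\ref{notations} codes $T$ by a subshift, as in \cite{CD}, and records a standard consequence of linear complexity (compare \cite[\S5]{BD1}).

Section~\ref{prep} contains two key lemmas. The first joins any word ending with a long unstable curve to any word beginning with a long stable curve. It plays the role of the Cantor rectangles in \cite[\S5]{BD1}. The second extracts a long core from every word. This is a decomposition in the spirit of \cite{CT}, found by looking for the last long ancestor, as in \cite{BD1,BCD}. We can glue only two words at a time, but this is enough to bound the normalised partition sums by a doubling argument (Proposition~\ref{count}). This step replaces the bootstrap, because it needs no lower bound on the growth of an individual curve.

Section~\ref{proof} deduces the theorems from this bound. Uniqueness combines an entropy inequality of Bowen \cite{Bo} with Pavlov's idea \cite{Pa1,Pa2} of concatenating typical words of two different measures. The Bernoulli property comes from finiteness of the information between past and future, a mechanism known from the theory of absolute regularity \cite{Be,Br}. The way $s_0$ enters \eqref{nbhd} is that of \cite{BD1}.

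\section{Notations. Coding. Branching Lemma}\label{notations}

Constants $C$ may depend on the table, the potential, and parameters already fixed, but never on words or times. The distance $d$ is the Euclidean one truncated at $1$, and it equals $1$ between different components of $M$. The involution $\iota(r,\vf)=(r,-\vf)$ conjugates $T$ to $T^{-1}$. So each geometric statement has a time reversal, which we use freely.

\subsection{Five Facts on Billiards}\label{facts}
A vector or an arc is \emph{increasing} if $dr\,d\vf\ge0$, and \emph{decreasing} if $dr\,d\vf\le0$. Let $\cC^u=\{\cK_{\min}\le d\vf/dr\le\cK_{\max}+1/\tau_{\min}\}$, and let $\cC^s$ be its image under $\iota$. Arcs tangent to these cones have uniformly bounded length.

\smallskip\noindent
{\bf(B1)} \emph{Hyperbolicity} \cite[\S\S2.11, 4.4, 4.6]{CM}. There is $\Lambda>1$ such that $DT^nv\in\cC^u$ and $\|DT^nv\|\ge C^{-1}\Lambda^n\|v\|$ for all increasing $v$ and $n\ge1$. The smooth pieces of the forward images of straight segments tangent to $\cC^u$ have curvature at most a constant $C_\cK$. An \emph{unstable} (\emph{stable}) \emph{curve} is an arc tangent to $\cC^u$ (to $\cC^s$) with curvature at most $C_\cK$.

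\smallskip\noindent
{\bf(B2)} \emph{Singularities} \cite[\S\S4.8--4.9]{CM}. For $n\ge1$, the set $\cS_n$ consists of $\cS_0$ and finitely many compact arcs tangent to $\cC^s$, and $\cS_0\cap T^{-n}\cS_0$ is finite. Each point of $\cS_n\setminus\cS_0$ lies on a strictly decreasing continuous arc in $\cS_n$ joining $\{\vf=\pi/2\}$ to $\{\vf=-\pi/2\}$. By Bunimovich's linear complexity bound \cite[Lemma~5.2]{Ch}, there is $K$ such that each point lies in the closure of at most $K(k+n)$ elements of $\MM_{-k}^n$, for $k+n\ge1$.

\smallskip\noindent
{\bf(B3)} \emph{Cylinders are connected} \cite[Lemma~3.3]{BD1}. If $w_0,\dots,w_{n-1}\in\MM_{-1}^1$, then $\bigcap_{i<n}T^{-i}w_i$ is empty or is an element of $\MM_{-1}^n$.

\smallskip\noindent
{\bf(B4)} \emph{H\"older continuity.} If $x,y$ lie in the same element of $\MM_0^1$, then
\[
d(Tx,Ty)+|\tau(x)-\tau(y)|\le Cd(x,y)^{1/2}\,,
\]
and $d(Tx,Ty)\le Cd(x,y)$ if $|\vf(Tx)|\le\vf_0$. (Unfolded in the plane, the two flights join the same two scatterers. The direction of such a flight and the sine of its angle of arrival are Lipschitz functions of $x$.)

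\smallskip\noindent
{\bf(B5)} \emph{Equidistribution and growth} \cite[Theorem~7.31 and \S5.10]{CM}. Let $m$ be the smooth invariant probability measure, and fix $\delta>0$. Each unstable curve $U$ of length at least $\delta$ carries a probability measure $m_U$ (normalised length on a homogeneous subarc) such that, uniformly in $U$:
\begin{itemize}
\item $\int f\circ T^n\,dm_U\to\int f\,dm$ for every H\"older function $f$;
\item $m_U\{r_n<\ve\}\le C\ve$ for all large $n$ and all $\ve>0$.
\end{itemize}
Here $r_n(x)$ is the distance from $T^nx$ to the ends of its component of $T^n(U\setminus\cS_n)$, measured along that component.

\smallskip
An element of $\MM_0^1$ consists of rays aimed at a single scatterer in the plane, so its projection to the boundary of its own scatterer misses an arc. Hence, for $k+n\ge1$, each cell of $\MM_{-k}^n$ lifts homeomorphically to the strip covering its component of $M$, and distinct lifts are at least some fixed $r_0>0$ apart.

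\begin{lemma}[Shape of Cells]\label{shape}
Let $k,n\ge1$.

(a) An increasing arc with both endpoints in one lift of an element of $\MM_0^n$ is contained in that lift. The same holds for decreasing arcs and $\MM_{-k}^0$.

(b) Let $x,y$ lie in the same element of $\MM_{-k}^n$. Then either $d(x,y)\le C\Lambda^{-k}$, or else $d(x,y)\le C\Lambda^{-n}$ and $Tx,Ty$ are joined by an arc tangent to $\cC^u$.
\end{lemma}

\begin{proof}
(a) Otherwise, by (B2), the arc meets a strictly decreasing arc in the lift of $\cS_n$ that cuts the strip in two. Its endpoints then lie on opposite sides, which is impossible.

(b) Join $x$ and $y$, in one lift of their cell, by a straight segment. If the segment is increasing, then it avoids $\cS_n$ by (a). Its images under $T$ and $T^n$ are then arcs tangent to $\cC^u$, of bounded length, and (B1) gives the second alternative. If it is decreasing, the time reversed argument gives the first.
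\end{proof}

\subsection{Words and Weights}
Our alphabet is $\cA=\MM_{-1}^1$. For a word $w=w_0\dots w_{n-1}$, put $|w|=n$ and $[w]=\bigcap_{i<n}T^{-i}w_i$, with $[\emptyset]=M$. Let $\cL_n$ be the set of words of length $n$ with $[w]\ne\emptyset$, and $\cL=\bigcup_{n\ge0}\cL_n$. By (B3), for $n\ge1$,
\begin{equation}\label{cells}
\{T^j[w]:w\in\cL_n\}=\MM_{-j-1}^{n-j}\,,\qquad-1\le j\le n\,.
\end{equation}
Each $[w]$, $w\in\cL$, is open, so it meets the full measure set $M'=M\setminus\bigcup_{n\in\mathbb Z}\cS_n$. In particular, words in $\cL$ can be extended on both sides.

Let $(X,\sigma)$ be the subshift of $\cA^{\mathbb Z}$ with language $\cL$. By Lemma~\ref{shape}(b), points whose itineraries agree on $[-n,n]$ are $C\Lambda^{-n}$-close. We may thus identify $M'$, through itineraries, with a dense subset of $X$ on which $\sigma=T$. The inclusion $M'\to M$ extends to a continuous map $\pi:X\to M$. Similarly, $g|_{M'}$ extends to a continuous function on $X$, still called $g$. We have
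\begin{equation}\label{regular}
X\setminus M'=\bigcup_{k\in\mathbb Z}\sigma^{-k}\pi^{-1}(\cS_{-1}\cup\cS_1)\,.
\end{equation}
Indeed, suppose that $\omega$ is not in the right-hand side. Then each $\pi\sigma^k\omega$ lies in the open cell $\omega_k$, where $T$ is continuous. By density, $T\pi\sigma^k\omega=\pi\sigma^{k+1}\omega$, so $\pi\omega$ is a point of $M'$ with itinerary $\omega$. The other inclusion is clear.

The sums $Z_n=\sum_{w\in\cL_n}\sup_{[w]}e^{\Sigma_ng}$ are submultiplicative. By \eqref{cells} with $j=-1$, they are within a bounded factor of the sums over $\MM_0^{n+1}$ defining $P_*=P_*(g)$. So the limit $P_*$ exists, and $Z_n\ge e^{nP_*}$. Define the \emph{weight} of a word, and of a set of words, by
\[
p(w)=e^{-|w|P_*}\sup_{[w]}e^{\Sigma_{|w|}g}\,,\qquad p(\cD)=\sum_{w\in\cD}p(w)\,,\qquad q_n=p(\cL_n)\,.
\]
Then
\begin{equation}\label{q}
q_n\ge1\,,\qquad q_{n+k}\le q_nq_k\,,\qquad\tfrac1n\log q_n\to0\,.
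\end{equation}
If $x,y\in[w]$ and $0\le j<n=|w|$, then $d(T^jx,T^jy)\le C(\Lambda^{-j}+\Lambda^{j-n})$ by Lemma~\ref{shape}(b). Hence $\Sigma_ng$ varies by at most $C$ on $[w]$. It follows that, for $vw\in\cL$,
\begin{equation}\label{p}
p(vw)\le p(v)p(w)\le Cp(vw)\,,\qquad e^{-C|w|}\le p(w)\le e^{-\Delta|w|}\,.
\end{equation}

Until the proof of Theorem~\ref{general} is complete, we assume $\Delta>0$, fix $\gamma$ as in that theorem, and set
\[
\eta=\Delta-\gamma s_0\log2>0\,,\qquad\vartheta=e^{\eta-\Delta}=2^{-s_0\gamma}<1\,.
\]

\subsection{Branching}
For $E\subset M$, denote the forward and backward images of $E$ along a word $w$ by
\[
E_w=T^{|w|}(E\cap[w])\,,\qquad E^w=[w]\cap T^{-|w|}E\,.
\]
Thus $E_{vw}=(E_v)_w$ and $E^{vw}=(E^w)^v$. Choose $l\ge1$ with $K(l+1)\le e^{\eta l}$. By (B2), \eqref{cells}, and compactness, we can fix $\delta\in(0,1)$ such that any set of diameter less than $\delta$ meets at most $e^{\eta l}$ of the sets $[c]$, and at most $e^{\eta l}$ of the sets $T^l[c]$, for $c\in\cL_l$. We call a set \emph{small} if it is nonempty and its diameter is less than $\delta$.

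\begin{lemma}[Branching Lemma]\label{branch}
Let $E\subset M$ and $k\ge0$. At most $Ce^{\eta k}$ words $b\in\cL_k$ are such that $E_{b'}$ is small for every nonempty prefix $b'$ of $b$. At most $Ce^{\eta k}$ words $a\in\cL_k$ are such that $E^{a'}$ is small for every nonempty suffix $a'$ of $a$. The constant $C$ does not depend on $E$.
\end{lemma}

\begin{proof}
Read $b$ from the left in blocks of $l$ letters. Once a nonempty prefix $b'$ has been read, the next full block $c$ is such that $[c]$ meets the small set $E_{b'}$. This leaves at most $e^{\eta l}$ choices. The first block and the final incomplete block have at most $(\#\cA)^l$ choices each. For $a$, read from the right.
\end{proof}

\section{Preparations}\label{prep}

Let $\cL^s$ be the set of nonempty words $w$ such that $[w]$ contains a stable curve of length at least $\delta$. Let $\cL^u$ be the set of nonempty words $w$ such that $T^{|w|-1}[w]$ contains an unstable curve of length at least $\delta$. Time reversal, $w\mapsto\iota w_{|w|-1}\dots\iota w_0$, exchanges $\cL^s$ and $\cL^u$.

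\subsection{First Key Lemma}

\begin{lemma}[Connecting Long Words]\label{connect}
For each $z\in\cL$, possibly empty, there is $N$ with the following property. For all $v\in\cL^u$, $w\in\cL^s$, and $i,j\ge N$, there are words $a,b$ of lengths $i,j$ such that $vazbw\in\cL$.
\end{lemma}

\begin{proof}
Let $U\subset T^{|v|-1}[v]$ and $W\subset[w]$ be the curves in the definitions. It suffices to show that
\begin{equation}\label{meet}
[z]\cap T^n(U\setminus\cS_n)\cap T^{-n'}(W\setminus\cS_{-n'})\ne\emptyset
\end{equation}
for all $n,n'$ beyond a threshold independent of $U$ and $W$. Indeed, for $n=i+1$ and $n'=|z|+j$, the itinerary of a point in this set contains the required word.

Fix $\ve>0$ with $8C\ve<m([z])$, where $C$ is the constant in (B5). Take finitely many disjoint open squares in $[z]$, of total measure at least $m([z])/2$, with a common side $\rho\ll\ve$, and at distance at least a large multiple of $\rho$ from $\cS_0$ and from the complement of $[z]$. Suppose that an unstable curve and a stable curve each contain a point of the same square, and each extend by $\ve$ on both sides of that point. Then they meet in $[z]$, since $\cC^u$ and $\cC^s$ are uniformly transverse.

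For large $n$, equidistribution gives $m_U(T^{-n}B)\ge m(B)/2$ for each of our squares $B$. Say that $U$ \emph{misses} $B$ if $B$ contains no point $T^nx$ with $x\in U$ and $r_n(x)\ge\ve$. The squares missed by $U$ have total measure at most $2m_U\{r_n<\ve\}\le2C\ve$. By time reversal, the same holds for $W$ and $T^{-n'}$. Since $4C\ve<m([z])/2$, some square is missed by neither curve. This proves \eqref{meet}.
\end{proof}

\subsection{Second Key Lemma}

\begin{lemma}[Every Word Has a Long Core]\label{core}
Each $w\in\cL$ can be assigned a factorisation $w=acb$, with \emph{core} $c\in\cL^s\cup\{\emptyset\}$, so that for all $c,i,k$, at most $Ce^{\eta(i+k)}$ words have core $c$, $|a|=i$, and $|b|=k$. The same holds with $\cL^u$ in place of $\cL^s$.
\end{lemma}

\begin{proof}
Two families of parallel lines, with different slopes in $\cC^s$, cut $M$ into pieces of diameter less than $\delta$. So there is a finite set $\Gamma$ of straight stable segments, each shorter than $r_0$, such that every connected set of diameter at least $\delta$ meets one of them.

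Write $w=vb$, where $v$ is the longest nonempty prefix of $w$ for which $M_v=T^{|v|}[v]$ is not small. If there is none, let $v$, $a$, and $c$ be empty. Given $v$ and $|b|=k$, Lemma~\ref{branch} with $E=M_v$ leaves at most $Ce^{\eta k}$ choices for $b$.

If $v$ is nonempty, then $M_v$ is connected by \eqref{cells}, so it meets some $V\in\Gamma$. For each nonempty suffix $c$ of $v$, the cell $M_c\in\MM_{-|c|-1}^0$ contains $M_v$. By Lemma~\ref{shape}(a), it meets $V$ in a single arc. Hence $V^c=T^{-|c|}(V\cap M_c)$ is a stable curve in $[c]$.

Write $v=ac$, where $c$ is the longest nonempty suffix of $v$ for which $V^c$ is not small. If there is none, let $c$ be empty. Then $c\in\cL^s\cup\{\emptyset\}$. Given $V$, $c$, and $|a|=i$, Lemma~\ref{branch} with $E=V^c$ leaves at most $Ce^{\eta i}$ choices for $a$. As $\Gamma$ is finite, this proves the first claim. The second is its time reversal.
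\end{proof}

For $\cD\subset\cL_n$, let $\cD_{i,k}$ be the set of cores of those words of $\cD$ for which $|a|=i$ and $|b|=k$. By \eqref{p}, $p(acb)\le e^{-\Delta(i+k)}p(c)$. So either version of Lemma~\ref{core} gives
\begin{equation}\label{trim}
p(\cD)\le C\sum_{i+k\le n}\vartheta^{i+k}\,p(\cD_{i,k})\,.
\end{equation}

\subsection{Counting. Gluing}

\begin{proposition}[Uniform Counting Bound]\label{count}
There is $C_*$ such that $1\le q_n\le C_*$ for all $n$.
\end{proposition}

\begin{proof}
Put $L_n^s=p(\cL^s\cap\cL_n)$ for $n\ge1$ and $L^s_0=1$, and define $L_n^u$ likewise. A bar denotes the maximum over the indices $0,\dots,n$. By \eqref{trim} with $\cD=\cL_n$,
\[
\bar q_n\le C\bar L_n^u\qquad\text{and}\qquad\bar q_n\le C\bar L_n^s\,.
\]
Lemma~\ref{connect}, with $z$ empty and both gaps equal to $N$, maps $(\cL^u\cap\cL_i)\times(\cL^s\cap\cL_j)$ injectively into $\cL_{i+j+2N}$. By \eqref{p} and \eqref{q},
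\[
L_i^uL_j^s\le Cq_{i+j+2N}\le Cq_{2N}\,q_{i+j}\,.
\]
If $i$ or $j$ is zero, then simply $L_i^uL_j^s\le q_{i+j}$. Therefore $\bar q_n^{\,2}\le C_*\bar q_{2n}$ for some $C_*$ and all $n$. Iterating,
\[
\bar q_{2^kn}/C_*\ge(\bar q_n/C_*)^{2^k}\,,\qquad\forall k\ge0\,.
\]
By \eqref{q}, the left-hand side is subexponential in $2^k$. This forces $\bar q_n\le C_*$.
\end{proof}

\begin{proposition}[Gluing Two Sets of Words]\label{glue}
For each $\alpha>0$ and $z\in\cL$, there are $R$ and $\beta>0$ with the following property. Let $n,n'>R$, and let $\cD\subset\cL_n$ and $\cD'\subset\cL_{n'}$ have weight at least $\alpha$. Then there is a set $\cE\subset\cL_{n+|z|+n'}$ of weight at least $\beta$ whose elements have the form $vzw$, where $v$ and $w$ differ in at most $R$ places from a word of $\cD$ and a word of $\cD'$, respectively.
\end{proposition}

\begin{proof}
Take $N$ from Lemma~\ref{connect}. Deleting the last $N$ letters of the words of $\cD$ gives a set of weight at least $\alpha/C_*$. Apply to it the $\cL^u$ version of \eqref{trim}. Each set of cores has weight at most $C_*$. So, for some $R_0=R_0(\alpha)$, the terms with $i+k>R_0$ contribute at most $\alpha/(2C_*)$. One of the remaining sets of cores must then have weight at least some $\alpha'=\alpha'(\alpha)>0$.

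Put $R=R_0+N$. We have found $\mathcal V\subset\cL^u$ with $p(\mathcal V)\ge\alpha'$, whose words come from words of $\cD$ by deleting $i$ letters on the left and $j\ge N$ letters on the right, for fixed $i,j$ with $i+j\le R$. Symmetrically, we find $\mathcal W\subset\cL^s$ with $p(\mathcal W)\ge\alpha'$, whose words come from words of $\cD'$ by deleting $i'\ge N$ letters on the left and $j'$ on the right, with $i'+j'\le R$.

Connect each pair in $\mathcal V\times\mathcal W$ through $z$ by Lemma~\ref{connect}, with gaps $j$ and $i'$. Then extend the result by $i$ letters on the left and $j'$ on the right. Distinct pairs give distinct words. By \eqref{p}, their total weight is at least $p(\mathcal V)p(\mathcal W)$ times a positive constant depending only on $R$ and $|z|$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

For a probability measure $\nu$ on $X$ and $w\in\cL_n$, write $\nu(w)=\nu\{\omega_0\dots\omega_{n-1}=w\}$. Put $\nu(\cD)=\sum_{w\in\cD}\nu(w)$ and $H_n(\nu)=-\sum_{w\in\cL_n}\nu(w)\log\nu(w)$.

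\subsection{Constructing the Measure}
For each $w\in\cL_n$, pick $\omega^w\in X$ that reads $w$ at positions $0,\dots,n-1$. Let $\nu_n=q_n^{-1}\sum_{w\in\cL_n}p(w)\delta_{\omega^w}$, and let $\mu$ be a weak limit point of $\frac1n\sum_{k<n}\sigma^k_*\nu_n$. Then $\mu$ is $\sigma$-invariant, and
\begin{equation}\label{gibbs}
0<\mu(z)\le C_*^2\,p(z)\,,\qquad\forall z\in\cL\,.
\end{equation}
Indeed, for $0\le k\le n-|z|$, the number $q_n\,\sigma_*^k\nu_n(z)$ is the weight of the words of $\cL_n$ that have $z$ at position $k$. It is at most $q_k\,p(z)\,q_{n-k-|z|}$. By Proposition~\ref{glue}, applied to $\cL_k$ and $\cL_{n-k-|z|}$ with $\alpha=1$, it is at least $\beta>0$ for all but boundedly many $k$. Since $1\le q_j\le C_*$ for all $j$, and cylinders are open and closed in $X$, we get \eqref{gibbs}.

Next, let $\nu$ be any probability measure on $X$ and $\cD\subset\cL_n$. Jensen's inequality, applied on $\cD$ and on its complement, gives
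\begin{equation}\label{bowen}
\begin{split}
H_n(\nu)+\int\Sigma_ng\,d\nu-nP_*&\le\sum_{w\in\cL_n}\nu(w)\log\frac{p(w)}{\nu(w)}\\
&\le\log(2C_*)+\nu(\cD)\log p(\cD)\,.
\end{split}
\end{equation}
If $\nu$ is $\sigma^\ell$-invariant, then $H_{j\ell}(\nu)\ge jh_\nu(\sigma^\ell)$ for all $j$. Taking $\cD=\cL_{j\ell}$ and $j\to\infty$, we obtain
\[
h_\nu(\sigma^\ell)+\int\Sigma_\ell g\,d\nu\le\ell P_*\,.
\]
We call a $\sigma^\ell$-invariant measure \emph{$\ell$-maximal} if equality holds. For such a measure, the left-hand side of \eqref{bowen} is nonnegative when $\ell$ divides $n$. In that case,
\begin{equation}\label{heavy}
\nu(\cD)\ge1/2\quad\Longrightarrow\quad p(\cD)\ge(2C_*)^{-2}\,.
\end{equation}
Finally, \eqref{gibbs} and the bounded variation of $\Sigma_ng$ on cylinders give $H_n(\mu)\ge nP_*-n\int g\,d\mu-C$. Hence $\mu$ is $\ell$-maximal for every $\ell\ge1$.

\subsection{Uniqueness}

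\begin{lemma}\label{unique}
For each $\ell\ge1$, the measure $\mu$ is the only $\ell$-maximal measure, and it is ergodic for $\sigma^\ell$.
\end{lemma}

\begin{proof}
Almost all $\sigma^\ell$-ergodic components of an $\ell$-maximal measure are $\ell$-maximal. So it suffices to rule out two distinct $\sigma^\ell$-ergodic $\ell$-maximal measures $\nu,\nu'$. Suppose they exist, and choose a word $y$ with $\nu(y)\ne\nu'(y)$. For a word $w$ of length divisible by $\ell$, let $F(w)$ be the proportion of the positions $0,\ell,2\ell,\dots$ of $w$ at which an occurrence of $y$ begins.

Take $R$ and $\beta$ from Proposition~\ref{glue}, for $\alpha=(2C_*)^{-2}$ and $z$ empty. Fix an integer $J$ with $(J-1)\beta>C_*$, and put $\ve=|\nu(y)-\nu'(y)|/(3J)$. For $n$ a large multiple of $\ell$ and $1\le j<J$, consider
\[
\{v\in\cL_{jn}:|F(v)-\nu(y)|<\ve\}\,,\qquad\{w\in\cL_{(J-j)n}:|F(w)-\nu'(y)|<\ve\}\,.
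\]
By the ergodic theorem and \eqref{heavy}, both sets have weight at least $\alpha$. Gluing them gives $\cE_j\subset\cL_{Jn}$ of weight at least $\beta$, on which
\[
\Bigl|F-\frac jJ\nu(y)-\frac{J-j}J\nu'(y)\Bigr|\le\ve+O(1/n)\,.
\]
The central values for different $j$ are at least $3\ve$ apart. So the sets $\cE_1,\dots,\cE_{J-1}$ are disjoint for large $n$. Then $q_{Jn}\ge(J-1)\beta>C_*$, contradicting Proposition~\ref{count}.
\end{proof}

\subsection{The Bernoulli Property}

\begin{lemma}\label{bern}
The system $(X,\sigma,\mu)$ is Bernoulli.
\end{lemma}

\begin{proof}
Let $\lambda$ be the product of the $\mu$-laws of the past $(\omega_i)_{i<0}$ and the future $(\omega_i)_{i\ge0}$. By \eqref{bowen} with $\cD=\cL_n$,
\[
nh_\mu(\sigma)\le H_n(\mu)\le nh_\mu(\sigma)+C\,.
\]
The relative entropy of $\mu$ with respect to $\lambda$ on the coordinates in $[-n,n)$ equals $2H_n(\mu)-H_{2n}(\mu)$, so it is at most $2C$. The corresponding densities thus form a uniformly integrable $\lambda$-martingale. Hence $\mu=\rho\lambda$ for some $\rho\in L^1(\lambda)$.

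Since $\cA$ is finite, the past and future tail $\sigma$-algebras agree mod $\mu$: both equal the Pinsker algebra $\Pi$ \cite{RS}. Suppose that $\Pi$ has no atom. Then, for any $J$, it contains a partition into $J$ sets of measure $1/J$. The $i$-th set agrees mod $\mu$ both with a set $E_i^-$ depending on the past and with a set $E_i^+$ depending on the future. The set $\bigcup_i(E_i^-\cap E_i^+)$ has $\mu$-measure $1$ and $\lambda$-measure at most $1/J$. For large $J$, this contradicts $\mu\ll\lambda$. So $\Pi$ has an atom. Since $\sigma$ permutes the atoms and preserves their measure, this atom is fixed by some $\sigma^\ell$. By Lemma~\ref{unique} it has full measure, so $\Pi$ is trivial.

Let $\cF^-$ be generated by the past, and $\cF_k$ by the past together with $(\omega_i)_{i\ge k}$. If $f$ is the product of a bounded function of the past and a bounded function of the future, then triviality of $\Pi$ and the reverse martingale theorem give
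\[
\mathbb E_\lambda(f\mid\cF_k)\to\mathbb E_\lambda(f\mid\cF^-)\quad\text{in }L^1(\lambda)\,.
\]
Such products span a dense subspace of $L^1(\lambda)$, so the same holds for $f=\rho$. Now $\mathbb E_\lambda(\rho\mid\cF^-)=1$, because $\mu$ and $\lambda$ agree on $\cF^-$. Thus the total variation of $\mu-\lambda$ on $\cF_k$ tends to zero. This is the weak Bernoulli property of the generating partition, which implies that the system is Bernoulli \cite{FO}.
\end{proof}

\subsection{Neighbourhoods of the Singularities}

\begin{lemma}\label{sing}
For $\ve\in(0,1/2)$, we have $\mu\{\omega:d(\pi\omega,\cS_{\pm1})<\ve\}\le C|\log\ve|^{-\gamma}$.
\end{lemma}

\begin{proof}
Put $\kappa=2^{-s_0n_0}<1$. By (B4) and the definition of $s_0$, following a common itinerary for at most $n_0$ steps takes a distance $d_0$ to at most $Cd_0^\kappa$. Iterating, and using $\sum_i\kappa^i<\infty$, we get
\begin{equation}\label{holder}
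d(T^jx,T^jy)\le C\,d(x,y)^{\kappa2^{-s_0j}}\,,\qquad\forall b\in\cL_j\,,\ \forall x,y\in[b]\,.
\end{equation}

The set $\cS_1$ is a finite union of short decreasing arcs. Let $\cN$ be the open $\ve$-neighbourhood of one such arc $S$; we may assume that $\ve$ is small. Choose $n$ with $\Lambda^{-n}\le\ve^2$. For $v\in\cL_n$, put $E(v)=\cN\cap T^n[v]$.

We claim that $E(v)$ has diameter at most $C\ve$. For $x,y\in E(v)$, apply Lemma~\ref{shape}(b) to $T^{-1}x$ and $T^{-1}y$, which lie in $T^{n-1}[v]\in\MM_{-n}^1$. In the first case, (B4) gives $d(x,y)\le C\ve$. In the second, $x$ and $y$ are joined by an arc tangent to $\cC^u$. Since $S$ is uniformly transverse to $\cC^u$, we again get $d(x,y)\le C\ve$.

Let $k$ be the largest integer with $2^{s_0k}\le c_0|\log\ve|$, where $c_0>0$ is a small constant. By \eqref{holder}, if $1\le|b'|\le k$, then $E(v)_{b'}$ has diameter at most $Ce^{-\kappa/c_0}<\delta$. By Lemma~\ref{branch}, for each $v$, at most $Ce^{\eta k}$ words $b\in\cL_k$ have $E(v)_b\ne\emptyset$.

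If $\pi\omega\in\cN$, then $v=\omega_{-n}\dots\omega_{-1}$ and $b=\omega_0\dots\omega_{k-1}$ form such a pair, since $\cN$ is open and $M'$ is dense in $X$. Summing \eqref{gibbs} over these pairs and using \eqref{p}, we find
\[
\mu(\pi^{-1}\cN)\le Cq_n\,e^{\eta k}e^{-\Delta k}\le C\,2^{-s_0\gamma k}\le C|\log\ve|^{-\gamma}\,.
\]
The argument for $\cS_{-1}$ is the time reversal of this one.
\end{proof}

\subsection{End of the Proofs}

\begin{proof}[Proof of Theorem~\ref{general}]
By Lemma~\ref{sing} and \eqref{regular}, $\mu(M')=1$. So $\mu$ is a $T$-invariant measure on $M$, with $h_\mu(T)+\int g\,d\mu=P_*$. It is Bernoulli by Lemma~\ref{bern}. It is positive on nonempty open sets by \eqref{gibbs} and continuity of $\pi$. It satisfies \eqref{nbhd} by Lemma~\ref{sing}. If $\Delta>s_0\log2$, we can take $\gamma>1$, and then
\[
\int|\log d(x,\cS_{\pm1})|\,d\mu=\int_0^\infty\mu\{d(x,\cS_{\pm1})<e^{-u}\}\,du<\infty\,.
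\]

Let $\nu\ne\mu$ be an ergodic $T$-invariant probability measure. If $\nu(M')=1$, then $\nu$ is a measure on $X$, and $h_\nu(T)+\int g\,d\nu<P_*$ by Lemma~\ref{unique}. Otherwise $\nu(\cS_0)>0$. By Poincar\'e recurrence, $\nu$ then charges one of the finite sets $\cS_0\cap T^{-n}\cS_0$, so it is carried by a periodic orbit. In this case $h_\nu(T)+\int g\,d\nu\le\sup g<P_*$.

Thus $P(g)=P_*$, and $\mu$ is the only ergodic equilibrium measure. By ergodic decomposition, it is the only equilibrium measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By (B4), $g=-t\tau$ is a potential. For $t\ge0$,
\[
\Delta=P_*(t)+t\tau_{\min}=P_*\bigl(-t(\tau-\tau_{\min})\bigr)\,.
\]
This is nonincreasing in $t$, because $\tau\ge\tau_{\min}$. So \eqref{sparse} gives $\Delta>s_0\log2$ for all $t\in[0,\htop(\Phi^1)]$, and Theorem~\ref{general} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flow}]
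Put $h=\htop(\Phi^1)$, which is positive since $h_m(T)>0$, and let $g=-h\tau$. The invariant probability measures of the flow are the normalised products $\nu\otimes\mathrm{Leb}$, with $\nu$ invariant under $T$. By Abramov's formula, their entropy is $h_\nu(T)/\int\tau\,d\nu$. Hence $P(g)=0$, and the MMEs correspond to the equilibrium measures of $g$.

As we just saw, an ergodic measure not carried by $M'$ is periodic, so it gives a value at most $-h\tau_{\min}<0$. The supremum $P(g)=0$ is therefore approached by measures $\nu$ on $M'$. For these, Jensen's inequality gives $H_n(\nu)+n\int g\,d\nu\le\log Z_n$, with no assumption on $\Delta$. Thus $P_*(g)\ge0>\sup g$, and Theorem~\ref{general} applies.
\end{proof}

\end{document}
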